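\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ta}{\tilde a}
\newcommand{\red}{^{\mathrm{red}}}
\newcommand{\cHom}{\mathcal H\mathrm{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
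\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Str}{Str}

\begin{document}

\title{Donaldson--Thomas sheaves in complex analytic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14N35; Secondary 32G13, 32J17, 32S30}
\keywords{Calabi--Yau threefold, d-critical locus, superconnection, orientation, Behrend function}
\maketitle

\begin{quotation}\small
\textbf{\textit{Abstract.}}
We prove that the moduli of compactly supported coherent sheaves on a complex threefold with a holomorphic volume form carry a canonical d-critical structure.
The threefold need not be algebraic, K\"ahler or compact, and the sheaves need not have locally free resolutions.
The result also applies to perfect complexes.
We show that moduli spaces of simple objects are orientable, so that they carry Donaldson--Thomas perverse sheaves.
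We also establish the Behrend function identities of Joyce and Song in this generality.
The main tool is the Chern--Simons functional of a holomorphic family of superconnections, which turns out to be a homotopy invariant modulo the square of the ideal of the base.
\end{quotation}

\tableofcontents

\section{Introduction}

Donaldson--Thomas theory begins with the observation that, on a complex threefold with a holomorphic volume form, the holomorphic structures on a vector bundle are the critical points of the holomorphic Chern--Simons functional \cite{DT,Th}.
Much of the theory rests on extending this picture from vector bundles to coherent sheaves.
For projective threefolds, Joyce and Song \cite{JS} proved that moduli of sheaves are locally critical loci, and deduced the identities for the Behrend function \cite{Be} that govern wall-crossing.
Joyce \cite{Jo} introduced d-critical structures to record the compatibility between the local charts.
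They exist on algebraic threefolds by the theory of shifted symplectic structures \cite{PTVV,BD,BBJ,BBBJ}.
Together with an orientation \cite{NO,JU}, they give the perverse sheaf that categorifies the invariants \cite{BBDJS,KL}.

Many threefolds with a holomorphic volume form are not algebraic.
Examples are general complex tori, compact quotients of $\mathrm{SL}_2(\C)$, the smoothings of Clemens and Friedman \cite{Fr}, and total spaces of canonical bundles of non-algebraic surfaces.
The results above do not reach their coherent sheaves.
The derived approach uses algebraic moduli stacks.
The gauge-theoretic approaches \cite{JS,KL,To} first replace a sheaf by vector bundles, whereas Voisin \cite{Vo} showed that a coherent sheaf on a three-dimensional torus may have no locally free resolution.
Karpov \cite{Ka} has recently proved a Darboux theorem for $(-2)$-shifted symplectic derived complex analytic spaces, which is the case relevant to fourfolds.

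In this paper we remove algebraicity from the threefold theory.
Throughout, $X$ is any complex manifold of dimension $3$ and $\Omega$ is a nowhere vanishing holomorphic $3$-form on it.
A \emph{family} over a complex space $B$ is a perfect complex on $X\times B$ whose support is proper over $B$.
The other notions are reviewed in Section~\ref{sec:basic}.

\begin{thm}[Critical structure, cf.\ Theorem~\ref{thm:critical}]\label{intro:critical}
Every family $\cE$ over $B$ determines a section $s(\cE)$ of Joyce's sheaf $\cS^0_B$, compatibly with isomorphisms and base change.
If $\cE$ is versal at every point, then $(B,s(\cE))$ is a d-critical locus.
\end{thm}

In other words, the analytic stack of compactly supported coherent sheaves on $X$ is d-critical.
In particular, the base of the semi-universal deformation of such a sheaf $F$ is the critical locus of a holomorphic function near the origin of $\Ext^1(F,F)$.

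\begin{thm}[Orientability, cf.\ Theorem~\ref{thm:orientation}]\label{intro:orientation}
Every moduli space of simple objects on $X$ is an orientable d-critical locus.
Hence it carries a perverse sheaf which is locally a sheaf of vanishing cycles, and whose pointwise Euler characteristic is the Behrend function.
\end{thm}

For a compactly supported coherent sheaf $F$, let $\nu(F)$ be the value at $F$ of the Behrend function of the stack of sheaves.

\begin{thm}[Behrend function identities, cf.\ Theorem~\ref{thm:Behrend}]\label{intro:Behrend}
The function $\nu$ satisfies the two identities of \cite[Theorem 5.11]{JS}.
\end{thm}

These results concern the structure of the moduli spaces.
We make no claim about their compactness, nor about deformation invariance of the resulting numbers.

We now describe the ideas of the proofs.
Block \cite{Bl} and Bismut--Shen--Wei \cite{BSW} showed that a coherent sheaf can always be represented by a flat antiholomorphic superconnection on a graded $C^\infty$ bundle.
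Superconnections have a Chern--Simons functional, familiar from open string field theory (cf.\ \cite{Di}).
Two points have to be settled before it can be used on a moduli space.

The first is that the superconnection is unique only up to homotopy equivalence; even the rank of the bundle is not determined.
Embed $B$ locally in a manifold $U$, with ideal $I$, and extend the family of superconnections arbitrarily over $U$.
This gives a holomorphic function $f$ on $U$.
We show that $f$ modulo $I^2$ is a homotopy invariant.
The reason is that $f$ is additive on cones, and that an acyclic family of flat superconnections is gauge equivalent to a constant one.

The second is that $B$ should be the critical locus of $f$ as a possibly non-reduced space.
This requires no gauge fixing.
A linear form on $I/\fm I$ that kills the partial derivatives of $f$ gives an obstruction class orthogonal to $\Ext^1$.
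The class vanishes by Serre duality, and versality then forces the linear form to be zero.

For Theorem~\ref{intro:orientation}, we identify the canonical bundle of the d-critical locus with a determinant of cohomology, and apply the symmetry argument of Nekrasov and Okounkov \cite{NO}.
For Theorem~\ref{intro:Behrend}, we follow the strategy of \cite{JS} and construct a chart invariant under a circle action.

\bigskip
\paragraph{\textbf{Notations and terminology}}
Complex spaces may be non-reduced and non-Hausdorff; local constructions are made on Hausdorff open subsets.
We write $\pi\colon X\times B\to B$ for the projection.
Restrictions and pullbacks of complexes are derived.
Gradings are cohomological and commutators are graded.
Artin rings are local $\C$-algebras of finite dimension.

\section{Basic notions}\label{sec:basic}

This section fixes the definitions and collects the standard facts that we use.

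\begin{defin}\label{def:versal}
A family $\cE$ over $B$ is \emph{versal} at $b\in B$ if the following hold:
\begin{enumerate}
\item The Kodaira--Spencer map $T_bB\to\Ext^1(\cE_b,\cE_b)$ is surjective.
\item Let $R'\to R$ be a surjection of Artin rings and let $\Spec R\to B$ be centered at $b$. If $\cE_R$ extends to a family over $R'$, then $\Spec R\to B$ extends to $\Spec R'$.
\end{enumerate}
It is \emph{semi-universal} at $b$ if moreover the map in (1) is bijective.
\end{defin}

Both conditions follow from formal versality in the usual sense.
A $B$-flat coherent sheaf on $X\times B$ is perfect, and a family over an Artin ring whose closed fiber is a sheaf is a flat sheaf.
So by \cite{ST}, every compactly supported coherent sheaf $F$ has a semi-universal family over a germ $(\Def(F),0)$.

\begin{defin}
A \emph{moduli space of simple objects} is a complex space $M$ with an open cover $\{M_\alpha\}$ and families $\cE_\alpha$ over $M_\alpha$ such that:
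\begin{enumerate}
\item $\cE_\alpha$ and $\cE_\beta$ are isomorphic locally over $M_\alpha\cap M_\beta$;
\item each $\cE_\alpha$ is semi-universal at every point;
\item each fiber $\cE_x$ satisfies $\Hom(\cE_x,\cE_x)=\C$ and $\Ext^{<0}(\cE_x,\cE_x)=0$.
\end{enumerate}
\end{defin}

\begin{eg}
If $X$ is compact, the moduli space of simple coherent sheaves \cite{KO} is an example.

If moreover $X$ is connected and $H^1(X,\cO_X)=0$, so is the Douady space of subspaces $Z\subset X$ of dimension at most one, with the universal ideal sheaf.
Indeed, let $\mathcal I$ be a flat deformation of $\mathcal I_Z$ over an Artin ring.
Its determinant is trivial, and the isomorphism $\mathcal I\simeq\det\mathcal I$ away from $Z$ extends by Hartogs' theorem to a map $\mathcal I\to\cO$.
This map is injective on the closed fiber, hence injective with flat cokernel, and it is unique up to a unit.
So $Z$ and $\mathcal I_Z$ have the same deformation functor.
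\end{eg}

Next we recall some notions from \cite[\S 2]{Jo}.
Every complex space $B$ carries a sheaf $\cS_B$.
Given a local closed embedding of $B$ in a manifold $U$, with ideal $I$, we have
\[\cS_B=\ker\big(d\colon\cO_U/I^2\to\Omega^1_U/I\Omega^1_U\big).\]
Sections pull back along holomorphic maps by pulling back functions.
There is a splitting $\cS_B=\C\oplus\cS_B^0$, where $\cS^0_B$ consists of the sections vanishing on $B\red$.
We identify $\cS^0_B$ with $\cS_B/\C$.

\begin{defin}
Let $s$ be a section of $\cS_B^0$.
The pair $(B,s)$ is a \emph{d-critical locus} if near every point there are an embedding $B\subset U$ and a holomorphic function $f$ on $U$ such that $B=\Crit(f)$ as complex spaces and $s=f+I^2$.
We call $(U,f)$ a \emph{critical chart}.
\end{defin}

In a critical chart, the Hessian of $f$ at $x\in B$ is nondegenerate on $T_xU/T_xB$.
Multiplication by its discriminant is an isomorphism
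\begin{equation}\label{eq:discriminant}
(\det T_x^*B)^{\otimes2}\xrightarrow{\ \sim\ }(\det T_x^*U)^{\otimes2}.
\end{equation}
By \cite[Theorem 2.28]{Jo}, the lines on the left form a holomorphic line bundle $K_{B,s}$ on $B\red$, characterized by the requirement that \eqref{eq:discriminant} be holomorphic in every critical chart.
An \emph{orientation} is a square root of $K_{B,s}$.

Finally, for a Fr\'echet space $V$, let $\cO_B(V)=\cO_B\mathbin{\widehat\otimes}V$ be the sheaf of $V$-valued holomorphic functions.
Completed tensor product with $V$ preserves exact sequences of nuclear Fr\'echet spaces (cf.\ \cite{KV}).
With Cartan's Theorem B, this shows that $\cO_B(V)$ is flat over $\cO_B$ and equal to $\cO_U(V)/I\cO_U(V)$.

Let $\cA^q$ be the sheaf on $X\times B$ of $(0,q)$-forms along $X$ depending holomorphically on $B$.
It is associated to $X'\times W\mapsto A^{0,q}(X')\mathbin{\widehat\otimes}\cO(W)$.
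The same exactness and the Dolbeault lemma show that $(\cA^\bullet,\bar\partial)$ is a resolution of $\cO_{X\times B}$.

\section{Dolbeault models}\label{sec:models}

Here we represent families by superconnections, adapting the arguments of \cite{Bl,BSW} to a singular parameter space and to compact supports.
Fix $b\in B$ and a compact subset $N\subset X$.
All objects are germs along $N\times\{b\}$, so we shrink $B$ freely.
The restriction of $\cA^0$ to $N\times\{b\}$ has partitions of unity, so taking global sections is exact on its modules.

\subsection{Cohesive modules}

A dg $\cA^\bullet$-module $\cM$ is \emph{induced} if its underlying graded module is $\cA^\bullet\otimes_{\cA^0}\cM_0$ for a bounded graded module $\cM_0$.
Then $\cM_0=\cM/\cA^{>0}\cM$ is a complex of $\cA^0$-modules.
We call $\cM$ \emph{cohesive} if $\cM_0$ is locally free of finite rank.
A map $\cM\to\cM'$ of induced modules is a \emph{strong equivalence} if $\cM_0\to\cM'_0$ is a quasi-isomorphism.
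The finite filtration by form degree shows that such a map is a quasi-isomorphism, and that so is
\begin{equation}\label{eq:lifting}
\Hom^\bullet_{\cA^\bullet}(P,\cM)\longrightarrow\Hom^\bullet_{\cA^\bullet}(P,\cM')
\end{equation}
for every cohesive $P$.

An idempotent matrix $e$ over $\cA^0$ is conjugate to its value $e(b)$, by the invertible matrix $1-e-e(b)+2e(b)e$.
Hence every cohesive module has the form
\begin{equation}\label{eq:cohesive}
P=(\cA^\bullet\otimes E,\ D+a),\qquad (D+a)^2=0 .
\end{equation}
Here $E$ is a bounded graded $C^\infty$ vector bundle near $N$, and $D$ is the differential at $b$.
The term $a$ is a holomorphic function on $B$, vanishing at $b$, with values in the elements of total degree $1$ of $A^{0,\bullet}(\End E)$.

\begin{defin}
A \emph{model} of a perfect complex $\cE$ is a cohesive module $P$ with a strong equivalence $P\to\cA^\bullet\otimes_{\cO}\cF$, where $\cF$ is a bounded complex of flat $\cO_{X\times B}$-modules representing $\cE$.
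\end{defin}

\begin{prop}\label{prop:models}
\begin{enumerate}
\item Every perfect complex has a model.
\item A morphism $\cE\to\cE'$ in the derived category lifts to a map between any two models. Its cone is a model of the cone. An isomorphism lifts to a homotopy equivalence.
\item A model at $b$ is a model at all nearby points, and models are stable under base change.
\item If $P$ is a model of $\cE$, then locally on $X$ it is homotopy equivalent to $\cA^\bullet\otimes_\cO G$, with $G$ a bounded complex of free modules of finite rank. The complex $\cHom_{\cA^\bullet}(P,P)$ represents $R\cHom(\cE,\cE)$.
\end{enumerate}
\end{prop}

\begin{proof}
A perfect complex over a soft sheaf of rings on a compact space receives a quasi-isomorphism from a bounded complex of finitely generated projective modules \cite[Proposition 2.3.2]{Il}.
Choose such a map $P_0\to\cA^0\otimes\cF$.
Since $\cA^\bullet$ is flat over $\cA^0$, Block's lifting theorem \cite[Theorem 3.13]{Bl} extends the differential of $P_0$ to a cohesive structure on $\cA^\bullet\otimes P_0$, and the map to a map of dg modules.
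This proves (1).

For (2), represent the morphism by a roof of bounded flat complexes.
A quasi-isomorphism between such complexes becomes a strong equivalence after tensoring with $\cA^\bullet$.
By \eqref{eq:lifting}, the roof lifts up to homotopy to the models, and the homotopy gives a strong equivalence between the cones.
By \eqref{eq:lifting} again, a strong equivalence of cohesive modules is a homotopy equivalence.

The cone of $P_0\to\cA^0\otimes\cF$ is perfect, so its acyclicity is an open condition.
It is also bounded and flat, so its acyclicity is preserved by base change.
This proves (3).

Locally $\cE$ is isomorphic to a complex $G$ as in (4), and $\cA^\bullet\otimes G$ is then a model.
So the first claim follows from (2).
The natural map $\cHom_{\cA^\bullet}(P,P)\to R\cHom_\cO(P,P)$ is a quasi-isomorphism for $P=\cA^\bullet\otimes G$, hence in general.
\end{proof}

\subsection{Acyclic modules}

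The next lemma is the source of homotopy invariance.
Let $v$ denote the component of $D$ of form degree $0$, so that $(E,v)$ is a complex of vector bundles.

\begin{lem}\label{lem:acyclic}
Let $P$ be as in \eqref{eq:cohesive}, with $(E,v)$ acyclic.
\begin{enumerate}
\item There is an $\cA^\bullet$-linear automorphism $g$ of degree $0$ with $g(b)=1$ and $D+a=gDg^{-1}$. It is the identity over every open subset of $X$ where $a$ vanishes.
\item Suppose that a graded subbundle $E'\subset E$ spans a dg submodule and that $(E',v)$ is acyclic. Then $g$ can be chosen to preserve this submodule, and to induce automorphisms as in (1) on the submodule and on the quotient.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a graded complement $C$ to the subbundle $\ker v$, and a local homogeneous frame $(c_i)$ of $C$.
The sections $c_i$ and $vc_i$ form a frame of $E$.
As $\cA^{>0}$ is nilpotent, the elements $c_i$ and $Dc_i$ form an $\cA^\bullet$-basis of $P$.
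Set
\[g(c_i)=c_i,\qquad g(Dc_i)=(D+a)c_i .\]
By the Leibniz rule, $g(c)=c$ and $g(Dc)=(D+a)c$ for every section $c$ of $C$.
So $g$ does not depend on the frame.
Since $D^2=(D+a)^2=0$, the equality $gD=(D+a)g$ holds on the basis, hence everywhere.
Clearly $g=1$ wherever $a=0$.
In particular $g(b)=1$, and $g$ is invertible.

For (2), take for $C$ the sum of a complement for $E'$ and a lift of a complement for $E/E'$.
\end{proof}

\subsection{Compact supports}

Let $\cE$ be a family, and let $S\subset X$ be the support of $\cE_b$.
Choose compact sets with $S\subset\operatorname{int}K$ and $K\subset\operatorname{int}N$.
After shrinking $B$, the support of $\cE$ lies in $\operatorname{int}K\times B$.
A model is \emph{normalized} if $a$ is supported in such a set $K$.

Normalized models exist for every $K$.
Indeed, choose an open set $W\supset S$ with $\overline W\subset\operatorname{int}K$, and apply Lemma~\ref{lem:acyclic} along $N\setminus W$.
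Let $\rho$ be a smooth function equal to $0$ near $\overline W$ and to $1$ near $X\setminus\operatorname{int}K$.
It suffices to replace $D+a$ by
\begin{equation}\label{eq:cutoff}
g_\rho^{-1}(D+a)g_\rho,\qquad g_\rho=1+\rho(g-1).
\end{equation}

Given a normalized model, let $\fg$ be the Fr\'echet space of elements of $A^{0,\bullet}(\End E)$ supported in $K$.
It is a dg algebra, possibly without unit, with differential $d=[D,-]$.
We set
\[d_a=d+[a,-],\qquad \fg_B=(\cO_B(\fg),d_a),\qquad \tau(y)=\int_X\Omega\wedge\Str(y).\]
The functional $\tau$ is concentrated in degree $3$.
It vanishes on commutators, and on coboundaries by Stokes' theorem.

\begin{lem}\label{lem:dga}
\begin{enumerate}
\item The complex $\fg_B$ is perfect and represents $R\pi_*R\cHom(\cE,\cE)$. In particular $H^i(\fg)=\Ext^i(\cE_b,\cE_b)$.
\item The pairing $\tau(yz)$ between $H^i(\fg)$ and $H^{3-i}(\fg)$ is perfect.
\item The derivative of $a$ along a vector in $T_bB$ is a cocycle representing its Kodaira--Spencer class.
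\item Let $R$ be an Artin ring, and let $a'\in\fm_R\otimes\fg^1$ satisfy $da'+a'^2=0$. Then $D+a'$ defines a family over $R$ deforming $\cE_b$, compatibly with change of $R$.
\end{enumerate}
\end{lem}

\begin{proof}
Away from the support of $\cE$, the module $P$ is locally contractible by Proposition~\ref{prop:models}(2).
Composition with a contraction contracts $\cHom_{\cA^\bullet}(P,P)$ and preserves supports.
So the subcomplex of sections supported in $K\times B$ also represents $R\cHom(\cE,\cE)$.
Its terms have proper support and are soft on the fibers of $\pi$, and its direct image is $\fg_B$.
This complex is bounded and flat, with coherent cohomology by Grauert's theorem, hence perfect.
The case where $B$ is a point gives the last claim of (1).

For (2) we use Serre's argument \cite{Se}.
By the above, the complexes of all forms and of compactly supported forms on $\operatorname{int}N$ with values in $\End E$ both have the finite-dimensional cohomology $H^*(\fg)$.
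The first is a Fr\'echet complex, so its differentials have closed range, and its topological dual has the dual cohomology.
Via $\tau$, this dual is the complex of compactly supported currents with values in $\End E$.
The inclusion of forms into currents is a quasi-isomorphism of complexes of fine sheaves, by Proposition~\ref{prop:models}(4) and the Dolbeault lemma.
This proves (2).

Over $\C[\varepsilon]/(\varepsilon^2)$, the complex with differential $D+\varepsilon y$ is an extension of $\cE_b$ by itself with connecting map $y$.
This is (3), and it fixes our sign convention.

In (4), we obtain a bounded complex of $R$-flat modules on $\operatorname{int}N\times\Spec R$ whose reduction represents $\cE_b$.
By d\'evissage its cohomology is coherent and supported in $S$.
It is perfect, because perfectness can be tested modulo a nilpotent ideal.
We extend it by zero.
\end{proof}

\section{The critical structure}\label{sec:critical}

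This section is devoted to the following statement.

\begin{thm}\label{thm:critical}
Every family $\cE$ over $B$ determines a section $s(\cE)\in H^0(B,\cS^0_B)$ with the following properties:
\begin{enumerate}
\item It commutes with base change, and it depends only on the isomorphism class of $\cE$ locally over $B$.
\item Suppose that $\cE$ is versal at $b$. Then near $b$ the pair $(B,s(\cE))$ has a critical chart $(U,f)$ with $T_bU=T_bB$.
\end{enumerate}
\end{thm}

\subsection{The Chern--Simons section}

Let $P$ be a cohesive module as in \eqref{eq:cohesive}, with $a$ supported in $K$.
Embed $B$ near $b$ in a manifold $U$, with ideal $I$, and lift $a$ to $\ta\in\cO_U(\fg^1)$.
Set
\[\Theta=d\ta+\ta^2\in I\cO_U(\fg^2),\qquad f=\tau\big(\tfrac12\ta\,d\ta+\tfrac13\ta^3\big)\in\cO_U .\]
Let $\partial_i$ be the coordinate vector fields on $U$.
The properties of $\tau$ give the first identity below, and the second is the Bianchi identity:
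\begin{equation}\label{eq:variation}
\partial_if=\tau(\partial_i\ta\cdot\Theta),\qquad d\Theta+[\ta,\Theta]=0 .
\end{equation}
In particular $\partial_if\in I$, so $f$ defines a germ $s(P)$ of section of $\cS^0_B$.
If we change $\ta$ by $\delta\in I\cO_U(\fg^1)$, then $f$ changes by $\tau(\delta\Theta)$ plus terms at least quadratic in $\delta$.
All of these lie in $I^2$.
So $s(P)$ is independent of the lift.
Since lifts can be pulled back, it is independent of the embedding and commutes with base change.

\begin{prop}\label{prop:invariance}
Let $P$ and $P'$ be normalized models of isomorphic families. Then $s(P)=s(P')$.
\end{prop}

\begin{proof}
Assume first that both models are defined along the same $N$.
Enlarging $K$, we may assume that it is also the same.
Let $Q$ be the cone of a homotopy equivalence $P\to P'$.
Its differential $D_Q+a_Q$ is triangular, with diagonal blocks those of $P'$ and $P[1]$.

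The off-diagonal block of $a_Q$ need not have compact support.
Choose an open set $W\supset K$ with $\overline W\subset\operatorname{int}N$, and apply Lemma~\ref{lem:acyclic}(2) along $N\setminus W$.
The resulting $g$ is triangular with identity diagonal blocks.
So the modification \eqref{eq:cutoff} makes $a_Q$ supported in a compact set $K'\subset\operatorname{int}N$, without changing its diagonal blocks.

We compute $s(Q)$ with two different lifts.
First take a triangular lift.
The supertrace only sees the diagonal blocks and changes sign under a shift, so
\[s(Q)=s(P')-s(P).\]
Next, Lemma~\ref{lem:acyclic}(1) applies to $Q$ along the whole of $N$.
It gives $D_Q+a_Q=gD_Qg^{-1}$ with $g-1$ supported in $K'$.
Lift $g$ to $\tilde g$ over $U$, with $\tilde g-1$ supported in $K'$, and take the lift $\tilde gD_Q\tilde g^{-1}-D_Q$ of $a_Q$.
Its curvature is zero, so its function $f$ is constant by \eqref{eq:variation}.
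Hence $s(Q)=0$.

Finally, let $N_1\subset N$ be a smaller compact neighborhood of $S$.
There is a model along $N$ with $a$ supported in $\operatorname{int}N_1$, and restricting it to $N_1$ does not change $f$.
So the choice of $N$ is immaterial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}(1)]
We have defined a germ at every point $b$.
A normalized model at $b$ is also one at a nearby point $x$, with $D$ replaced by $D+a(x)$ and $\ta$ by $\ta-a(x)$.
This changes neither $\partial_i\ta$ nor $\Theta$.
By \eqref{eq:variation}, it changes $f$ by a constant.
So the germs form a section of $\cS_B/\C$, and (1) follows from the above.
\end{proof}

\subsection{The Jacobian ideal}

\begin{proof}[Proof of Theorem~\ref{thm:critical}(2)]
We work in the local ring $\cO=\cO_{U,b}$, with maximal ideal $\fm$.
Choose the embedding so that $I\subset\fm^2$.
By Nakayama's lemma, it is enough to prove that the $\partial_if$ span $I/\fm I$.
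Suppose that $\lambda\colon I/\fm I\to\C$ is a nonzero linear form vanishing on all of them.

The curvature $\Theta$ has a class in $(I/\fm I)\otimes\fg^2$.
Let $\Theta_\lambda\in\fg^2$ be its image under $\lambda$.
Since $\ta(b)=0$, the identities \eqref{eq:variation} give
\[d\Theta_\lambda=0,\qquad \tau\big(\partial_i\ta(b)\cdot\Theta_\lambda\big)=\lambda(\partial_if)=0 .\]
The cocycles $\partial_i\ta(b)$ span $H^1(\fg)$, by Definition~\ref{def:versal}(1) and Lemma~\ref{lem:dga}(3).
So $\Theta_\lambda=dy$ for some $y\in\fg^1$, by Lemma~\ref{lem:dga}(2).

Let $I'\subset I$ be the kernel of $\lambda$, and choose $\varepsilon\in I$ with $\lambda(\varepsilon)=1$.
By the Artin--Rees lemma there is an $n$ with $I\cap\fm^n\subset\fm I$.
Set
\[R'=\cO/(I'+\fm^n),\qquad R=\cO/(I+\fm^n).\]
The image of $\varepsilon$ in $R'$ is nonzero, is killed by $\fm$, and spans the kernel of $R'\to R$.
Over $R'$ we have $\Theta=\varepsilon\,dy$.
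Hence $a'=\ta-\varepsilon y$ satisfies $da'+a'^2=0$.
By Lemma~\ref{lem:dga}(4), the family $\cE_R$ extends over $R'$.

By Definition~\ref{def:versal}(2), the projection $\cO\to R$ lifts to a homomorphism $\psi\colon\cO\to R'$ with $\psi(I)=0$.
The difference between $\psi$ and the projection $\cO\to R'$ is a derivation with values in $\C\varepsilon$.
It therefore vanishes on $\fm^2$, which contains $I$.
So the projection also kills $I$, which is absurd because $\varepsilon\neq0$ in $R'$.

Thus the $\partial_if$ generate $I$ at $b$, and by coherence they do so near $b$.
\end{proof}

\section{Orientations}\label{sec:orientation}

Let $M$ be a moduli space of simple objects.
By Theorem~\ref{thm:critical}, the sections $s(\cE_\alpha)$ glue to a d-critical structure $s$ on $M$.
Our aim in this section is the following result.

\begin{thm}\label{thm:orientation}
The line bundle $K_{M,s}$ has a holomorphic square root.
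\end{thm}

\subsection{The canonical bundle}

Fix $b\in M$, a family $\cE$ over a neighborhood $B$ of $b$, and a normalized model.
Choose a quasi-isomorphism $V\to\fg_B$ near $b$, where $V$ is a bounded complex of finite free modules whose differential vanishes at $b$.
By simplicity and duality, $V$ lies in degrees $0$ to $3$, and $V^0$ and $V^3$ have rank one.
The map $V^0\to V^1$ is zero, since the identity of $\cE$ gives a cocycle generating $V^0$.
The map $V^2\to V^3$ is zero, since $\tau$ kills its image and is an isomorphism on $V^3$.
In particular, the local automorphisms of $\cE$ are the units of $\cO_B$.

\begin{prop}\label{prop:canonical}On $B\red$ there is an isomorphism $K_{M,s}\simeq\det R\pi_*R\cHom(\cE,\cE)$.
At each point it is induced by the Kodaira--Spencer isomorphism, by duality, and by the identity and the trace.
\end{prop}

\begin{proof}
Take $U$ with $T_bU=T_bB$, and let $c_1,\dots,c_n$ be the images in $\fg_B$ of a basis of $V^2$.
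They are cocycles, and $n=\dim U$.

By the Bianchi identity, $\Theta$ defines a cocycle of $\fg_B\otimes I/I^2$.
By flatness, $V\otimes I/I^2\to\fg_B\otimes I/I^2$ is a quasi-isomorphism.
Changing $\ta$ by $\delta\in I\cO_U(\fg^1)$ changes $\Theta$ by $d_a\delta$ modulo $I^2$.
So we can choose the lift in such a way that
\[\Theta\equiv\textstyle\sum_j g_jc_j\pmod{I^2},\qquad g_j\in I .\]
The matrix $\tau(\partial_i\ta\cdot c_j)$ is invertible at $b$, by Lemma~\ref{lem:dga}.
After changing the basis of $V^2$, it is the identity over $B$.
Then \eqref{eq:variation} gives $g_j\equiv\partial_jf$ modulo $I^2$.
Differentiating the congruence for $\Theta$ and restricting to $B$, we obtain
\[d_a(\partial_i\ta)=\textstyle\sum_j(\partial_i\partial_jf)\,c_j .\]

Let $\mathcal H$ be the complex $T_U|_B\to T_U^*|_B$ in degrees $1$ and $2$ given by the Hessian.
The last formula says that $\partial_i\mapsto\partial_i\ta$ and $\partial_j^*\mapsto c_j$ define a chain map $\mathcal H\to\fg_B$.
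Adding the identity and an element of $V^3$ of trace $1$, we get
\[\Psi\colon\cO_B\oplus\mathcal H\oplus\cO_B[-3]\longrightarrow\fg_B .\]
At a point $x\in B$, the cohomology of the fiber of $\mathcal H$ consists of $T_xB$ and $T_x^*B$.
On $T_xB$ the map $\Psi$ is the Kodaira--Spencer isomorphism.
Moreover $\tau(\Psi(w)\Psi(\xi))=\xi(w)$ for $w\in T_xB$ and $\xi\in T_x^*B$, so on $T_x^*B$ it is the inverse transpose.
Hence $\Psi$ is a quasi-isomorphism on every fiber, and therefore a quasi-isomorphism.

For a vector space $T$, normalize the sign in $\det(T[-1]\oplus T^*[-2])\simeq(\det T^*)^{\otimes2}$ so that this identification is multiplicative in $T$, and takes the trivialization defined by a nondegenerate symmetric form to its discriminant.
Then $\det\Psi$ identifies $(\det T_U^*)^{\otimes2}|_B$ with $\det\fg_B$.
Its composite with \eqref{eq:discriminant} is the pointwise isomorphism in the statement, which is thus holomorphic.
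\end{proof}

\subsection{The square root}

\begin{proof}[Proof of Theorem~\ref{thm:orientation}]
We may assume that $M$ is connected, and we restrict everything to reduced spaces.
On $M_\alpha\times M_\beta$, consider the line bundle $\det R\pi_*R\cHom(\cE_\alpha,\cE_\beta)$, where the two families are pulled back from the two factors.
Rescaling them by units $u$ and $u'$ acts on this line bundle by $(u'/u)^{\chi}$, where $\chi=\chi(\cE_x,\cE_y)$.
This number is constant on $M\times M$, and it is zero on the diagonal by duality.
So these line bundles glue to a line bundle $L$ on $M\times M$.
The isomorphisms of Proposition~\ref{prop:canonical} agree pointwise on overlaps, so the restriction of $L$ to the diagonal is $K_{M,s}$.

Apply Lemma~\ref{lem:dga} to $\cE_\alpha\oplus\cE_\beta$.
The trace gives a pairing
\[R\pi_*R\cHom(\cE_\alpha,\cE_\beta)\otimes R\pi_*R\cHom(\cE_\beta,\cE_\alpha)\longrightarrow\cO[-3],\]
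which is perfect because it is so on fibers.
On fibers it does not depend on the models, since $\tau$ vanishes on commutators and coboundaries.
Taking determinants, we obtain an isomorphism $\iota\colon\sigma^*L\to L$, where $\sigma$ exchanges the two factors.
The pairing is graded symmetric, so $\iota\circ\sigma^*\iota$ equals $\pm1$ at every point, and is therefore constant.
Multiplying $\iota$ by $\sqrt{-1}$ if necessary, we make $L$ equivariant under $\sigma$.

The obstruction to a holomorphic square root of $K_{M,s}$ is its first Chern class modulo $2$, in $H^2(M,\Z/2)$.
As $M$ is locally contractible, this group agrees with singular cohomology, with no separation hypothesis \cite{Pe}.
So a class vanishes if its pullback to every finite complex vanishes.
In our case this holds by Lemma~\ref{lem:symmetric}.
\end{proof}

By \cite[Theorem 6.9]{BBDJS}, an oriented complex analytic d-critical locus carries a perverse sheaf which, in each critical chart, is the perverse sheaf of vanishing cycles twisted by a rank one local system.
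Its pointwise Euler characteristic is the Behrend function, by \eqref{eq:Milnor} below.
So Theorem~\ref{intro:orientation} follows.

\section{The Behrend function identities}\label{sec:Behrend}

We use two properties of the Behrend function $\nu_Z$ of a complex space $Z$ (cf.\ \cite{Be} and \cite[\S 4]{JS}).
First, $\nu_Z(z)$ depends only on the germ $(Z,z)$, and is multiplied by $(-1)^r$ on taking the product with $(\C^r,0)$.
Second, if $Z=\Crit(f)\subset U$, then
\begin{equation}\label{eq:Milnor}
\nu_Z(z)=(-1)^{\dim U}\big(1-\mu_f(z)\big),
\end{equation}
where $\mu_f(z)$ is the Euler characteristic of the Milnor fiber of $f$ at $z$.
For a compactly supported coherent sheaf $F$, we write $e^i(F)=\dim\Ext^i(F,F)$ and
\[\nu(F)=(-1)^{e^0(F)}\,\nu_{\Def(F)}(0).\]

\begin{thm}\label{thm:Behrend}
Let $F_1$ and $F_2$ be compactly supported coherent sheaves on $X$.
Set $V_+=\Ext^1(F_2,F_1)$ and $V_-=\Ext^1(F_1,F_2)$, and let $F_u$ be the extension with class $u\in V_\pm$.
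Then
\[\nu(F_1\oplus F_2)=(-1)^{\chi(F_1,F_2)}\,\nu(F_1)\,\nu(F_2),\]
\[\int_{\bP(V_+)}\nu(F_u)\,d\chi-\int_{\bP(V_-)}\nu(F_u)\,d\chi=(\dim V_+-\dim V_-)\,\nu(F_1\oplus F_2).\]
\end{thm}

\subsection{Deformation functors}

For a dg algebra $\fg$, let $\Def_\fg$ be the functor on Artin rings of solutions of $da+a^2=0$ modulo gauge equivalence.
It has tangent space $H^1(\fg)$ and is invariant under quasi-isomorphisms \cite{Ma}.

\begin{lem}\label{lem:hull}
Let $\fg$ be the dg algebra of a model of a compactly supported coherent sheaf $F$.
Then the completion of $\Def(F)$ at $0$ is a hull of $\Def_\fg$.
\end{lem}

\begin{proof}
The inclusion of $\fg$ in the full endomorphism algebra of the model is a quasi-isomorphism.
Homotopy equivalent modules have quasi-isomorphic endomorphism algebras.
So the choice of model does not matter, and we take the fiber at $0$ of a normalized model of the semi-universal family.

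Then $a$ defines a map from the formal germ of $\Def(F)$ to $\Def_\fg$.
It is bijective on tangent spaces by Lemma~\ref{lem:dga}(3).
By Lemma~\ref{lem:dga}(4) and versality, a point lifts along a small extension whenever its image does.
The tangent space acts transitively on the lifts of the image, so the map is smooth.
\end{proof}

\subsection{An invariant chart}

The construction in this subsection is Kuranishi's (cf.\ \cite{GM,JS,To}).
Let $F=F_1\oplus F_2$, and take a model $P_1\oplus P_2$, with dg algebra $\fg$.
Let $\fh\supset\fg$ consist of the forms supported in $K$ whose component of form degree $q$ lies in the Sobolev space $W^{7-q,2}$.
This is a Hilbert space on which the product, $d$ and $\tau$ are continuous.
The inclusion $\fg\subset\fh$ is a quasi-isomorphism, by the proof of Lemma~\ref{lem:dga}(1) and the Dolbeault lemma for Sobolev spaces.
In particular $d$ has closed range.

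Choose a space $H\subset\fg$ of cocycles representing the cohomology.
Choose a continuous projection $p$ onto $H$ and a continuous operator $h$ of degree $-1$ with
\[dh+hd=1-p,\qquad h^2=hp=ph=pd=0 .\]
We make these choices separately on the four blocks $\Hom(P_i,P_j)$.

The map $y\mapsto y+h(y^2)$ is biholomorphic near $0\in\fh^1$.
So on a small ball $U\subset H^1$ there is a unique holomorphic map $\ta$ with small values such that
\[\ta(u)+h\big(\ta(u)^2\big)=u .\]
Define $\Theta$ and $f$ from $\ta$ as in Section~\ref{sec:critical}, and let $Z\subset U$ be the subspace defined by $p(\ta^2)=0$.

\begin{lem}\label{lem:chart}
After shrinking $U$, we have $Z=\Crit(f)$, and $\Theta$ vanishes on $Z$.
\end{lem}

\begin{proof}
We compute
\[\Theta=\ta^2-dh(\ta^2)=p(\ta^2)+hd(\ta^2)=p(\ta^2)+h[\Theta,\ta].\]
The operator $1-h[-,\ta]$ is invertible near the origin.
Let $g_j$ be the coordinates of $p(\ta^2)$ in a basis of $H^2$.
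Then $\Theta=\sum_j g_jc_j$, where the $c_j$ are holomorphic and the $c_j(0)$ form the chosen basis.
By \eqref{eq:variation}, we have $\partial_if=\sum_j\tau(\partial_i\ta\cdot c_j)g_j$.
The matrix of coefficients is invertible at $0$ by duality.
\end{proof}

For $u\in U\cap V_\pm$ we have $u^2=0$, so $\ta(u)=u$ and $u\in Z$.
By Proposition~\ref{prop:models}(2), the differential $D+u$ gives a model of $F_u$.

\begin{prop}\label{prop:nearby}
After shrinking $U$, for every $u\in U\cap V_\pm$ there is an isomorphism of germs
\[(Z,u)\simeq(\Def(F_u),0)\times(\C^r,0),\qquad r=e^0(F)-e^0(F_u).\]
\end{prop}

\begin{proof}
Let $\fh_u$ be $\fh$ with the differential $d_u=d+[u,-]$.
As above, it is quasi-isomorphic to the dg algebra of a model of $F_u$.
The operator $hd$ is the identity on the closed subspace $C=\operatorname{im}h$.
So $hd_u$ is invertible on $C$ for small $u$.

We claim that the map from the formal germ $(Z,u)$ to $\Def_{\fh_u}$ given by $\ta-u$ is smooth.
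Let $R'\to R$ be a small extension with kernel $J$, let $z\in Z(R)$ be centered at $u$, and let $a'$ be a solution of $da'+a'^2=0$ over $R'$ lifting $\ta(z)$.
Since $h\ta=0$, we have $ha'\in J\otimes C^0$.
A gauge transformation which is trivial over $R$ adds to $a'$ an arbitrary element of $J\otimes d_u\fh^0$.
So we can arrange that $ha'=0$.
Then
\[a'=pa'+hda'=pa'-h(a'^2).\]
Thus $a'=\ta(z')$ with $z'=pa'$.
Moreover $p(a'^2)=-pda'=0$, so $z'$ is a point of $Z(R')$ lifting $z$.
This proves the claim.

The same computation identifies $T_uZ$ with $\{y\in\fh^1: hy=d_uy=0\}$.
Set $H_u=\ker h\cap\ker(hd_u)$.
It is a subcomplex of $\fh_u$.
The invertibility of $hd_u$ on $C$ gives
\[\fh=d_uC\oplus\ker h,\qquad \ker h=C\oplus H_u .\]
Hence $H_u$ computes the cohomology of $\fh_u$.
Since also $\ker h=C\oplus H$, it is isomorphic to $H$ as a graded vector space.
In particular it vanishes in negative degrees, and the differential $H_u^0\to H_u^1$ has rank $r$.
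As $T_uZ$ is the space of $1$-cocycles of $H_u$, our smooth map has relative dimension $r$.

By Lemma~\ref{lem:hull}, the two germs in the statement are formally isomorphic.
They are then isomorphic by Artin's theorem \cite{Ar}.
\end{proof}

Combining Proposition~\ref{prop:nearby} with \eqref{eq:Milnor}, we obtain:

\begin{cor}\label{cor:nu}
For every $u\in U\cap V_\pm$, including $u=0$, we have
\[\nu(F_u)=(-1)^{e^0(F)+e^1(F)}\big(1-\mu_f(u)\big).\]
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:Behrend}]
Write $H^1=V_0\oplus V_+\oplus V_-$, where $V_0=\Ext^1(F_1,F_1)\oplus\Ext^1(F_2,F_2)$.
Let the circle act by scaling $P_1$.
It acts on these three summands with weights $0$, $1$ and $-1$.
It commutes with $h$ and preserves $\tau$, so $f$ is invariant.

On $V_0$ the map $\ta$ is block diagonal.
So $f|_{V_0}$ is the sum, in separate variables, of the functions $f_1$ and $f_2$ constructed in the same way from $F_1$ and $F_2$.
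Lemma~\ref{lem:circle}(1) and the Thom--Sebastiani theorem give
\[1-\mu_f(0)=\big(1-\mu_{f_1}(0)\big)\big(1-\mu_{f_2}(0)\big).\]
Apply Corollary~\ref{cor:nu} at $u=0$ to $F$, to $F_1\oplus0$ and to $F_2\oplus0$.
The exponent of the resulting sign is
\[\dim\Hom(F_1,F_2)+\dim\Hom(F_2,F_1)+\dim V_++\dim V_- .\]
By duality this is congruent to $\chi(F_1,F_2)$ modulo $2$, which proves the first identity.
The second follows from Corollary~\ref{cor:nu} and Lemma~\ref{lem:circle}(2), since $\chi(\bP(V_\pm))=\dim V_\pm$.
\end{proof}

\section{Appendices}

\subsection{Symmetric line bundles}

The following lemma is the topological content of the argument of Nekrasov and Okounkov \cite{NO}.

\begin{lem}\label{lem:symmetric}
Let $\Sigma$ be a finite CW complex, and let $L$ be a complex line bundle on $\Sigma\times\Sigma$ which is equivariant for the exchange of the factors.
Then the first Chern class of its restriction to the diagonal $\Delta$ vanishes modulo $2$.
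\end{lem}

\begin{proof}
We may assume that $\Sigma$ is connected, and we use coefficients in $\Z/2$.
Let $t$ generate $H^1(B\Z/2)$.
By Steenrod's computation \cite{SE}, the equivariant cohomology of $\Sigma\times\Sigma$ is spanned by transfers and by the classes $t^i\mathsf P(x)$, where the external square $\mathsf P$ is additive modulo transfers.
So the equivariant Chern class of $L$ is the sum of a transfer, a multiple of $t^2$, and a class $\mathsf P(x)$ with $x\in H^1(\Sigma)$.

We restrict it to $H^*_{\Z/2}(\Delta)=H^*(\Sigma)[t]$.
Transfers restrict to zero, and $\mathsf P(x)$ restricts to $x^2+tx$.
On the other hand, $\Z/2$ acts on $L|_\Delta$ by a character.
So the restriction equals $c_1(L|_\Delta)$ plus a multiple of $t^2$.
Comparing coefficients gives $x=0$ and $c_1(L|_\Delta)=x^2=0$.
\end{proof}

\subsection{Milnor fibers of invariant functions}

The next lemma is the local computation underlying \cite[\S 10]{JS}.
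We include a short proof.

\begin{lem}\label{lem:circle}
Let the circle act on $V=V_0\oplus V_+\oplus V_-$ with weights $0$, $1$ and $-1$.
Let $f$ be an invariant holomorphic germ at the origin with $f(0)=0$.
\begin{enumerate}
\item We have $\mu_f(0)=\mu_{f|V_0}(0)$.
\item For small nonzero $u\in V_\pm$, the number $\mu_f(u)$ is a constructible function of $[u]\in\bP(V_\pm)$, and
\[\int_{\bP(V_+)}\mu_f\,d\chi-\int_{\bP(V_-)}\mu_f\,d\chi=(\dim V_+-\dim V_-)\,\mu_f(0).\]
\end{enumerate}
\end{lem}

\begin{proof}
The circle acts on the Milnor fiber of $f$ at the origin, and its fixed locus is the Milnor fiber of $f|_{V_0}$.
This proves (1).

By rescaling, $f$ extends to a $\C^*$-invariant function on a set of the form
\[\{|x_0|<\epsilon,\ |x_+||x_-|<\epsilon^2\}.\]
So it descends to a holomorphic germ on the affine quotient $Q=V/\!/\C^*$, which contains $V_0$.

Consider the manifolds $Y_\pm=\{x_\pm\neq0\}/\C^*$ and the proper maps $q_\pm\colon Y_\pm\to Q$.
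They are bijective over $Q\setminus V_0$ and have fiber $\bP(V_\pm)$ over each point of $V_0$.
Hence, as constructible functions,
\[q_{+*}1-q_{-*}1=(\dim V_+-\dim V_-)\,1_{V_0}.\]
Taking Euler characteristics of nearby cycles commutes with proper pushforward \cite{Ve}.
We apply this operation for $f$ to both sides and evaluate at the origin.
Since the quotient map onto $Y_\pm$ is a submersion, the Milnor fiber of $f\circ q_\pm$ at $[u]$ has Euler characteristic $\mu_f(u)$.
So the left side gives the difference of the two integrals.
The right side gives $(\dim V_+-\dim V_-)\,\mu_{f|V_0}(0)$, and we conclude by (1).
\end{proof}

\end{document}
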